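# Statistical complexity and metric entropy of the kicked top model at strong kicks

Claude

*Autonomous unpublished manuscript*

**Abstract**

The statistical complexity of the classical kicked top is studied analytically. For every precession angle $p$ with $\sin p\neq0$ and every sufficiently large kick strength $k$, we prove that the map is Bernoulli on a set whose complement has area $O(k^{-\alpha})$, where $\alpha>0$ is an absolute constant. Its Kolmogorov–Sinai entropy is $\log(k|\sin p|)-1+O(k^{-\alpha}\log k)$. Along almost every orbit of this chaotic sea, the normalized Shannon entropy is within a negative power of $k$ of one, and the statistical complexity is within a negative power of $k$ of zero. These bounds are uniform in the resolution of the measurement.

## 1 Introduction

This article concerns the classical kicked top of Haake, Kuś and Scharf [5] under strong driving. Fülöp [4] computed its entropy $H$ and its statistical complexity [6, 8] along finite orbits. The main finding was that $H$ approaches one and the complexity approaches zero in the chaotic range of $k$.

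A simulation with finitely many cells cannot tell whether this persists at finer resolution and longer times. We prove that it does for all large $k$, by showing that a single chaotic ergodic component fills nearly the whole sphere. We also prove the asymptotic formula $\log(k|\sin p|)-1$ for the Lyapunov exponent, which has been supported by heuristics and numerics [3, 14].

We know of no published proof that the kicked top has positive metric entropy for even one value of $k$. Positive exponents have been proved for related systems with noise: for twists of the sphere by Ledrappier, Shub, Simó and Wilkinson [7], and for the kicked rotor (the standard map) by Blumenthal, Xue and Young [2].

The closest deterministic results concern the rotor. A preprint of OpenAI [10] proves positive metric entropy for all large parameters, and obtains an ergodic component of unspecified positive area. Slijepčević [13] proves that the entropy is $\log k+O(1)$, and that the points with small exponent have area $O(1/\log k)$. Both proofs use the explicit form of the rotor. Neither gives the constant term of the entropy or a component of nearly full area.

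From [10] we take the plan of combining an estimate for cancellations of growth with a product estimate for past and future. We also take the matching of scales and the nested covering used in Section 4. Two ingredients are new.

- Cancellations for the top are excluded by a sign obstruction in the heights of the forward and backward orbits.
- The balance across scales of [10, 13] is replaced by one recursion, $q_N\le C(q_{N-1}^{5/4}+k^{-\alpha})$, for the area of the points that lose growth before time $N$. This yields the power rate.

Section 2 bounds the complexity measures on a large ergodic component. Section 3 introduces the model and states the theorem. Section 4 treats cancellations and Section 5 treats stable curves. The proof is completed in Section 6.

## 2 Statistical Complexity Measures

### 2.1 Information measures and distances

Let $P=(p_1,\dots,p_m)$, $m\ge2$, be a probability distribution and let $P_e$ be the uniform one. Put $S[P]=-\sum p_i\log p_i$ and $H[P]=S[P]/\log m$. The Euclidean, Wootters, Kullback–Leibler and Jensen–Shannon distances from $P_e$ are

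$$D_E=\sum(p_i-1/m)^2,\qquad D_W=\arccos\sum\sqrt{p_i/m},$$

$$D_{KL}=\log m-S[P],\qquad D_{JS}=S\Big[\frac{P+P_e}2\Big]-\frac{S[P]+S[P_e]}2 .$$

Dividing a distance by its maximum gives a disequilibrium $Q$. The corresponding statistical complexity is $\mathcal C=HQ$.

### 2.2 Orbits in a large ergodic component

Divide a phase space with invariant probability $\mu$ into $m$ cells of equal measure. Let $P(x)$ be the vector of limiting frequencies with which the orbit of $x$ visits the cells.

**Lemma 1.** *Let $\Lambda$ be an ergodic component with $\mu(\Lambda)\ge1-\varepsilon$, where $\varepsilon\le1/2$. For almost every $x\in\Lambda$ the distribution $P(x)$ satisfies*

$$1-H\le\frac{2\varepsilon}{\log m},\quad \mathcal C_{KL}\le\frac{2\varepsilon}{\log m},\quad \mathcal C_E\le\frac{4\varepsilon}m,\quad \mathcal C_{JS}\le8\varepsilon,\quad \mathcal C_W\le2\sqrt\varepsilon. \tag{1}$$

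*Proof.* By the ergodic theorem $p_i\le1/(m(1-\varepsilon))$. Hence $D_{KL}\le2\varepsilon$, $D_E\le2\varepsilon/m$ and $\cos D_W\ge\sqrt{1-\varepsilon}$. Since $S\le\log m$, also $D_{JS}\le D_{KL}/2$.

The maxima of $D_{KL},D_E,D_W,D_{JS}$ are at least $\log m$, $1/2$, $\pi/4$ and $1/8$, the last by Pinsker's inequality. Finally $H\le1$. ∎

## 3 Kicked top model

**Classical kicked top.** The phase space is the unit sphere $\mathbb S$ with normalized area $\mu$. Write

$$x=(X,Y,z)=(\rho\cos\phi,\rho\sin\phi,z),\qquad a=(0,0,1).$$

Let $R_z(t)$ be the rotation by $t$ about $a$, and let

$$Rx=(X\cos p+z\sin p,\;Y,\;z\cos p-X\sin p).$$

The kicked top is the map

$$Tx=R_z(k\,a\cdot Rx)\,Rx .$$

It preserves the area form $\det(x,\cdot,\cdot)=d\phi\wedge dz$. We write $x_n=T^nx$. If $\sin p=0$, then $z^2$ is conserved, so this case must be excluded.

**Theorem.** *There is an absolute constant $\alpha>0$ with the following property. For every $p$ with $\sin p\ne0$ there are $k_0$ and $C$ such that, for every $k\ge k_0$:*

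1. *There is an invariant set $\Lambda$ with $\mu(\Lambda)\ge1-Ck^{-\alpha}$ on which $T$ is Bernoulli.*
2. *The metric entropy $h_\mu(T)$ and the Lyapunov exponent on $\Lambda$ both differ from $\log(k|\sin p|)-1$ by at most $Ck^{-\alpha}\log k$.*
3. *For every $m\ge2$, every partition into $m$ cells of equal area, and almost every $x\in\Lambda$, the bounds (1) hold with $\varepsilon=Ck^{-\alpha}$.*

**Symmetry and derivative.** Let $I=\mathrm{diag}(-1,1,1)$ and $J=IR$. The isometry $J$ reverses orientation, and

$$J^2=\mathrm{Id},\qquad RJ=I,\qquad JTJ=T^{-1}.$$

The formula for $T$ defines an entire map of $\mathbb C^3$, with

$$DT(x)v=R_z(k\,a\cdot Rx)Rv+k\,(a\cdot Rv)\;a\times Tx. \tag{2}$$

Put $M=k+1$. For $x\in\mathbb S$ we have

$$\|DT(x)\|\le M,\qquad \|DT(x')-DT(x)\|\le Ck^2|x'-x|, \tag{3}$$

whenever $x'\in\mathbb S$, or $x'\in\mathbb C^3$ and $|x'-x|\le1/k$.

From now on $\|DT^n(x)\|$ is the norm on the tangent plane. For $0\le N\le\infty$ define

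$$G_N(\beta)=\{x:\|DT^n(x)\|\ge M^{(1-\beta)n}\text{ for all }0\le n\le N\},\qquad q_N(\beta)=1-\mu(G_N(\beta)).$$

**Constants.** We use absolute constants $\tau\ge\kappa>\eta>\alpha>0$. The constant $\kappa$ comes from Proposition 5, and $\eta=\kappa/1200$, $\alpha=\eta/6$. Throughout, $k$ is large, and $C,c>0$ are independent of $k$ and of all times.

The letter $K$ denotes $k^{C_0\tau}$, where the absolute constant $C_0$ may change from one occurrence to the next. It changes finitely many times. We fix $\tau\le1/100$ so small that always $K\le k^{1/100}$.

**Degenerate points.** The height $z_1=z\cos p-\rho\cos\phi\sin p$ of $Tx$ satisfies

$$dz_1=Y\sin p\,(d\phi+F\,dz),\qquad F=\frac{A+B\cos\phi}{\sin\phi},\quad A=\frac{\cot p}{\rho},\quad B=\frac z{1-z^2}. \tag{4}$$

Let $\mathcal D$ be the set of $x$ such that one of $|Y|,|A+B|,|A-B|$ is less than $k^{-\alpha}$ at $x$ or at $Jx$. With $z=\cos\vartheta$ we have $|A\pm B|\ge|\sin(\vartheta\pm p)|$. Hence $\mu(\mathcal D)\le Ck^{-\alpha}$. Note that $\rho(x)$, $\rho(Tx)$ and $|\sin\phi|$ are all at least $|Y|$.

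**Tangent dynamics.** The first lemma is standard; compare [1].

**Lemma 2.** *Fix $0<\beta\le1/10$. If $x\in G_N(\beta)$, there is a unit tangent vector $e$ with $|DT^ne|\le M^{-(1-4\beta)n}$ for $n\le N$. For finite $N\ge1$ one can take the most contracted vector of $DT^N$.*

*Proof.* Let $f_n$ be the most contracted unit vector of $DT^n$. Then

$$\|DT^{n+1}\|\sin\angle(f_n,f_{n+1})\le|DT^{n+1}f_n|\le M/\|DT^n\|.$$

Summing gives $\angle(f_n,f_N)\le CM^{\beta-2(1-\beta)n}$. For $N=\infty$ the directions converge and we use their limit. Thus $|DT^nf_N|\le CM^{\beta-(1-2\beta)n}$, which suffices for $n\ge1$. ∎

**Lemma 3.** *Let $|Y(x)|\ge k^{-\alpha}/2$ and let $v$ be a unit tangent vector at $x$.*

*(a) If $v=a\times x/\rho$, or if $|DT^{-1}v|\le M^{-3/5}$, then*

$$|DTv|=k|Y\sin p|\,\frac{\rho(Tx)}{\rho(x)}\,\big(1+O(k^{-1/2})\big)\ge M^{1-3\alpha}.$$

*(b) If $|DTv|\le1$, then $|dz(v)|\ge1/K$ and $d\phi(v)/dz(v)=-F+O(K/k)$.*

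*Proof.* (a) In the second case, (2) at $T^{-1}x$ shows that $v$ is within $2M^{-3/5}$ of $\pm a\times x/\rho$. In both cases apply (2) at $x$, using $a\cdot R(a\times x)=Y\sin p$.

(b) By (2), $k\rho(Tx)|dz_1(v)|\le2$. So (4) gives $|d\phi(v)+F\,dz(v)|\le K/k$. Both claims follow, since $|F|\le K$ and $1\le|d\phi(v)|+|dz(v)|/\rho$. ∎

Let $v_i=DT^i(x_0)v_0$, with $v_0\neq0$ tangent. Call $n$ a *hyperbolic time* if $|v_i|\le M^{-(1-\tau)(n-i)}|v_n|$ for $0\le i\le n$.

**Lemma 4.** *Let $n$ be a hyperbolic time. Let $\gamma_0$ be the great circle with $\gamma_0(0)=x_0$ and $\gamma_0'(0)=v_0$, and put $\gamma_i=T^i\gamma_0$. For a small constant $c$ set*

$$\varrho_i=c\,M^{(1-2\tau)(n-i)-2\tau}/|v_n| .$$

*Then for $i\le n$ and complex $|\theta|\le\varrho_i$,*

$$|\gamma_i'(\theta)-v_i|\le\frac{|\theta|}{2\varrho_i}|v_i|,\qquad |\gamma_l(\theta)-x_l|\le1/k\quad(l<i).$$

*Proof.* For $i=0$ use $\varrho_0|v_0|\le c$ and $|\gamma_0'-v_0|\le C|\theta||v_0|^2$.

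Suppose the claim holds below $i$. The radii decrease with the index, so for $l<i$ we have $|\gamma_l-x_l|\le2|\theta||v_l|\le1/k$. By (3),

$$|\gamma_{l+1}'-v_{l+1}|\le M|\gamma_l'-v_l|+Ck^2|\theta||v_l|^2 .$$

Since $|v_n|\le M^{n-i}|v_i|$, we also have $M^{i-l}|v_l|\le M^{\tau(n-l)}|v_i|$. Therefore

$$\frac{|\gamma_i'-v_i|}{|v_i|}\le C|\theta|\sum_{l<i}M^{1+\tau(n-l)}|v_l|\le C|\theta||v_n|M^{2\tau-(1-2\tau)(n-i)} .$$

This closes the induction if $c$ is small. ∎

## 4 Cancellations of growth

Growth accumulated in the past is undone in the future when one vector is contracted in both time directions. We show that this is exponentially rare.

**Proposition 5.** *There are $\kappa\in(0,\tau]$, $c>0$ and $n_0$, independent of $p$ and of $\alpha\in(0,\tau]$, with the following property. Let $Z_n$ be the set of $x$ such that*

- *some unit tangent vector $e$ at $x$ satisfies $|DT^{n}e|,\ |DT^{-n}e|\le M^{-(1-\kappa)n}$, and*
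- *at most $\kappa n$ of the points $x_j$, $|j|\le n$, lie in $\mathcal D$.*

*Then $\mu(Z_n)\le k^{-cn}$ for all $n\ge n_0$.*

*Proof.*

**Step 1: reduction to a great circle.** Let $\gamma$ be a great circle of unit speed, with normal $\nu=\gamma\times\gamma'$. Let $\Theta$ be the set of $\theta$ such that $\gamma(\theta)\in Z_n$ with $e$ proportional to $\nu+r\gamma'(\theta)$ for some $|r|\le1$. Fix one such $r=r(\theta)$ for each $\theta\in\Theta$.

Half of the directions at a point make an angle of at least $\pi/4$ with a given line. By averaging over great circles, it suffices to bound the outer measure of $\Theta$ uniformly in $\gamma$.

Put $(\gamma^+,\nu^+)=(\gamma,\nu)$ and $(\gamma^-,\nu^-)=(J\gamma,J\nu)$. On each of these two *sides* define

$$\gamma_j=T^j\gamma^\pm,\qquad t_j=\gamma_j',\qquad \nu_j=DT^j\nu^\pm,\qquad e_j=\nu_j+r\,t_j .$$

The function $r$ is the same on both sides. Since $J$ reverses orientation,

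$$t_j\times\nu_j=\pm\gamma_j \tag{5}$$

on side $\pm$. This identity extends to complex $\theta$.

Let $\phi_j,z_j$ be the coordinates of $\gamma_j$. On a given side, call $j\in[2,n-1]$ *good* at $\theta\in\Theta$ if $j-1$ and $j$ are hyperbolic times for $(t_i)$, $\gamma_j\notin\mathcal D$, and $|e_{j+1}|\le|e_j|$.

**Step 2: expansion on one side.** Let $j$ be good at $\theta_0$ and put $L=\phi_j'(\theta_0)$. In this step the norms $|t_i|$ are taken at $\theta_0$.

By (2), $|z_j'(\theta_0)|\ge|t_{j-1}|/K$. Also $\phi_j=\psi_j+kz_j$, where $\psi_j$ is the azimuth of $R\gamma_{j-1}$, and $|\psi_j'|\le K|t_{j-1}|$. Thus $|t_j|/K\le|L|\le K|t_j|$. Lemma 4 at time $j-1$ gives, for $1\le\lambda\le k/K$ and complex $|\theta-\theta_0|\le\lambda/|L|$,

$$\phi_j'(\theta)=L\big(1+O(K\lambda/k)\big),\qquad kz_j'(\theta)=L\big(1+O(K\lambda/k)\big). \tag{6}$$

We claim that there is a real polynomial $\Pi^\pm$ of degree at most 40 such that

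$$r(\theta)=\Pi^\pm(\theta)\mp\frac{F(\phi_j(\theta),z_j(\theta))+O(K/k)}{\phi_j'(\theta)^2} \tag{7}$$

at every $\theta\in\Theta$ with $|\theta-\theta_0|\le k^{7/8}/|L|$ at which $j$ is good.

For a covector $\ell$ at $\gamma_i$, put $r[\ell]=-\ell(\nu_i)/\ell(t_i)$. This number does not change when $\ell$ is pulled back by $T$. We have

$$r-r[d\phi_j]=d\phi(e_j)/\phi_j',\qquad \phi_j'\,dz(e_j)-z_j'\,d\phi(e_j)=\pm1,$$

the second identity by (5). Lemma 3(b) now gives (7) with $r[d\phi_j]$ in place of $\Pi^\pm$.

It remains to approximate $r[d\phi_j]$ by a polynomial. For two covectors at $\gamma_i$, (5) gives

$$|r[\ell]-r[\ell']|\le \frac{C\,|\gamma_i|\,|\ell|\,|\ell'|}{|\ell(t_i)\,\ell'(t_i)|}. \tag{8}$$

Let $\ell_i(v)=t_i(\theta_0)\cdot v$. Then $r[\ell_0]=0$, so

$$r[d\phi_j]=\sum_{i=0}^{j-2}\big(r[\ell_{i+1}]-r[\ell_i]\big)+\big(r[d\phi_j]-r[\ell_{j-1}]\big).$$

Put $d=j-2-i$. By Lemma 4 and (8), the term with index $i$ is holomorphic on the disc about $\theta_0$ of radius $M^{(1-2\tau)d}k/(K|L|)$. On this disc it is bounded by

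$$CM/(|t_i||t_{i+1}|)\le KM^{2d+4}/L^2 .$$

The last term obeys the same bounds with $d=0$. Indeed, the covector $d\psi_j+k\,dz_j$ at $\gamma_{j-1}$ has norm at most $Kk$, and (6) applies.

By Cauchy's estimate, the Taylor remainders of degree 40 on $|\theta-\theta_0|\le k^{7/8}/|L|$ add up to at most

$$\sum_{d\ge0}\frac{KM^{2d+4}}{L^2}\big(Kk^{-1/8}M^{-(1-2\tau)d}\big)^{41}\le\frac K{kL^2}.$$

This proves (7).

**Step 3: comparison of the two sides.** Call $(j,i)$ *matched* at $\theta$ if $j$ is good on side $+$, $i$ is good on side $-$, and

$$k^{-1/4}\le|t_i^-|/|t_j^+|\le Mk^{-1/4}.$$

Let $L^\pm$ be the two derivatives of the azimuth, and put $\sigma=\operatorname{sign}(L^+L^-)$. A matched pair has one of two types. It is *locked* if $|z_i^-+\sigma z_j^+|\le k^{-1/4}$, and *unlocked* otherwise.

*Claim.* If $(j,i)$ is matched at $\theta_0$, there is $w$ with

$$k^{-1/4}/K\le w\,|t_j^+(\theta_0)|\le Kk^{7/8} \tag{9}$$

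such that the points of $\Theta\cap[\theta_0-w,\theta_0+w]$ at which $(j,i)$ is matched with the same type are covered by $C$ intervals of length $k^{-c}w$.

*Locked type.* Take $w=k^{7/8}/\max|L^\pm|$. By (6), $\sigma$ is constant on the window. The two terms of $(z_i^-+\sigma z_j^+)'$ have the same sign, so this derivative has modulus at least $\max|L^\pm|/(2k)$. The locked points therefore lie in one interval of length at most $4k^{-1/8}w$.

*Unlocked type.* Suppose first that $|L^-|\le k^{1/4}|L^+|$. Number the sides so that $|L_1|\ge|L_2|$, and put

$$w=10/|L_1|,\qquad \xi=|L_1|(\theta-\theta_0),\qquad \lambda_b=L_b/|L_1|\quad(b=1,2).$$

Then $|\lambda_1|=1$ and $k^{-1/4}/K\le|\lambda_2|\le1$. Let $\phi_b,z_b,A_b,B_b$ be the values at $\theta_0$ and at the chosen index of side $b$. Set

$$s_b=\sin(\phi_b+\lambda_b\xi),\qquad c_b=\cos(\phi_b+\lambda_b\xi),\qquad U_b=A_b+B_bc_b .$$

Subtract the two equations (7), use (6) with $\lambda=10$, and clear denominators. At all matched points of the window we obtain

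$$|g(\xi)|\le Kk^{-1/2},\qquad g=U_1s_2+\lambda_2^{-2}U_2s_1-\Pi\,s_1s_2, \tag{10}$$

where $\Pi$ is a fixed real polynomial of degree at most 40.

If instead $|L^-|>k^{1/4}|L^+|$, let side 1 be side $+$ and define $w,\xi$ as above. The fraction in (7) on side $-$ is then at most $Kk^{-1/2}/L_1^2$. So (10) holds with $g=U_1-\Pi s_1$.

In both cases $g$ solves a linear differential equation of order 200 with constant coefficients, whose characteristic roots have modulus at most 2. Hence the norm of $(g,g',\dots,g^{(199)})$ is comparable on $[-10,10]$ to its value $\Gamma$ at $0$.

We show that $\Gamma\ge k^{-1/3}$. Suppose not, and take two consecutive zeros of $s_1$ in $[-10,10]$. There $|U_1|=|A_1\pm B_1|\ge k^{-\alpha}$, which rules out the second case.

In the first case we get $s_2=O(Kk^{-1/3})$ at both zeros. Their distance is $\pi$, so $\lambda_2$ is within $Kk^{-1/3}$ of an integer. The lower bound on $|\lambda_2|$ excludes the integer $0$. Hence

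$$\lambda_2=\sigma\lambda_1+O(Kk^{-1/3}).$$

It follows that $\Pi s_1s_2=O(K)$ on $[-10,10]$. Since $|s_1s_2|\ge1/4$ on an interval of fixed length, also $\Pi=O(K)$ on $[-10,10]$. Evaluating $\lambda_1c_1c_2\,g'$ at either zero now gives

$$\sigma(A_1c_1+B_1)+A_2c_2+B_2=O(Kk^{-1/3}).$$

From one zero to the other, $c_1$ and $c_2$ change sign, up to the same error. Adding the two equations gives $\sigma B_1+B_2=O(Kk^{-1/3})$.

The function $B(z)$ is odd and $B'\ge1$. So $|z_2+\sigma z_1|\le Kk^{-1/3}$, and the pair is locked at $\theta_0$. This contradiction proves $\Gamma\ge k^{-1/3}$.

Now divide $[-10,10]$ into $C$ intervals, on each of which one derivative $g^{(l)}$, $l<200$, has modulus at least $c\Gamma$. If $l=0$, no point of the interval satisfies (10). If $l\ge1$ and $l+1$ points satisfying (10) are mutually $h$-separated, their divided difference gives

$$c\Gamma\le CKk^{-1/2}h^{-l}.$$

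Thus $h\le k^{-c}$, which proves the claim.

**Step 4: counting and covering.** This step follows [10]. Let $\theta\in\Theta$. On each side $|t_n||e_n|\ge1$ by (5). Hence the nonnegative numbers $1-\log_M(|t_{i+1}|/|t_i|)$, $0\le i<n$, have sum at most $\kappa n+1$. By the Pliss lemma [12], at most $(\kappa n+1)/\tau$ indices fail to be hyperbolic times.

Similarly, the nonnegative numbers $1+\log_M(|e_{i+1}|/|e_i|)$ have sum at most $\kappa n$, so $|e_i|$ increases at most $\kappa n$ times. Each side thus has at most $C(\kappa n+1)/\tau$ indices that are not good, with $C$ absolute.

For an even $j\in[n/4,n/2]$ that is good on side $+$, let $i(j)$ be the first index with $|t_i^-|\ge k^{-1/4}|t_j^+|$. It exists in $[1,n]$, and $|t_{i(j)}^-|<Mk^{-1/4}|t_j^+|$. From one such $j$ to the next, $|t_j^+|$ grows by a factor of at least $M^{2(1-\tau)}$. So $i(j)$ is strictly increasing.

For small $\kappa$ and $n\ge n_0$, we obtain $\lceil n/10\rceil$ matched pairs, increasing in both indices. These pairs with their types form a *pattern*. There are at most $8^n$ patterns.

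Fix a pattern and let $\Theta'$ be the set of $\theta$ having it. Let $w_l(\theta)$ be the radius given by the claim for the $l$-th pair. By (9), $w_{l+1}\le k^{-1/2}w_l$. Let $V_l$ be the union over $\theta\in\Theta'$ of the open intervals with centre $\theta$ and radius $w_l(\theta)/5$.

By the Vitali selection there is a disjoint subfamily such that every interval of the family meets a selected one of at least half its radius. The centre of the former then lies in the window of the latter. By the claim, $|V_{l+1}|\le Ck^{-c}|V_l|$. Since $\Theta'\subset V_l$ for all $l$,

$$|\Theta|\le2\pi\,8^n(Ck^{-c})^{n/10-1}.$$

This proves the proposition, with a smaller $c$. ∎

## 5 Stable curves

Let $\mathbb P$ be the joint law of the heights $(z_0,z_1)$ of $x$ and $Tx$ under $\mu$. It does not depend on $k$, and both marginals are uniform on $[-1,1]$. We label long stable curves by a small perturbation of $z_1$.

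**Proposition 6.** *For $5\le N\le\infty$ there is a Borel function $\zeta:\mathbb S\to\mathbb R$ with two properties.*

*(a) If $Tx\in G_N(\eta)\setminus\mathcal D$ and $\zeta(x')=\zeta(x)$, then $Tx'\in G_N(6\eta)$. If $N=\infty$, then also $|x_n-x_n'|\to0$.*

*(b) The law of $(\zeta(Jx),\zeta(x))$ is within $Ck^{-\alpha}$ of $\mathbb P$ in total variation.*

*Proof.* Call a unit tangent vector $e$ at $y$ *admissible* if $|Y(y)|\ge k^{-\alpha}/2$ and $e_n=DT^ne$ satisfies $|e_n|\le M^{-(1-5\eta)n}$ for $n\le N$. Put $\epsilon_N=M^{-1.9N}$ and $\epsilon_\infty=0$.

**Step 1: a Lipschitz estimate.** For admissible $(y,e)$ and $(y',e')$ put $W_n=\det(y_n,e_n,e_n')$. We claim that

$$|W_{n+1}-W_n|\le Ck^2\,|y_n-y_n'|\,|e_{n+1}|\,|e_{n+1}'|. \tag{11}$$

Write $x=Ry_n$, $V=a\times x$, $u=a\cdot Re_n$ and $f=Re_n+kuV$, and likewise with primes. Put $d=|x-x'|$. By (2), $e_{n+1}=R_z(k\,a\cdot x)f$, and $u=a\cdot f$. Hence

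$$W_{n+1}=\det(x,f,f')+O(kd|f||f'|),$$

$$W_n=\det(x,f,f')-ku'\det(x,f,V')-ku\det(x,V,f')+k^2uu'\det(x,V,V').$$

The last three determinants equal $-u+O(d|f|)$, $u'+O(d|f'|)$ and $O(d)$. The terms $\pm kuu'$ cancel, and (11) follows.

Since $|y_n-y_n'|\le CM^n|y-y'|$ and $|W_N|\le\epsilon_N$, summing (11) gives $|W_0|\le K|y-y'|+\epsilon_N$. By Lemma 3(b), the slopes $b=d\phi(e)/dz(e)$ therefore satisfy

$$|b|\le K,\qquad |b-b'|\le K(|y-y'|+\epsilon_N).$$

Describe $y$ by $\omega=(\psi,z)$, where $\psi=\phi-kz$ is the azimuth before the kick, lifted to $\mathbb R$. The slope of $e$ becomes $s=dz/d\psi=1/(b-k)$. Thus

$$|s|\le2/k,\qquad |s-s'|\le(K/k)|\omega-\omega'|+\epsilon_N .$$

**Step 2: definition of $\zeta$.** Following McShane [9], set

$$\tilde s(\omega)=\inf\{s'+(K/k)|\omega-\omega'|\},$$

where the infimum is over all admissible data, and truncate $\tilde s$ to $[-2/k,2/k]$. This function is $(K/k)$-Lipschitz on $\mathbb R^2$. It differs from each admissible slope by at most $\epsilon_N$.

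Let $(\psi,z)$, $\psi\in(-\pi,\pi]$, be the polar coordinates of $Rx$. Define $\zeta(x)$ as the value at $\psi=0$ of the solution of $dz/d\psi=\tilde s$ through that point. By Gronwall's inequality, $\zeta-z$ is $O(1/k)$ and is a $(K/k)$-Lipschitz function of $(\psi,z)$.

**Step 3: proof of (a).** Let $y=Tx$ and take $e$ from Lemma 2. For finite $N$, the time $N$ is hyperbolic for the reversed tangent orbit $(Jy_{N-i},Je_{N-i})$. Lemma 4 gives an arc through $y$, of length at least $1/K$ on each side, whose unit tangents $v$ satisfy

$$|DT^nv|\le3M^{-(1-4\eta)n}\qquad(n\le N).$$

For $N=\infty$ take a limit of these arcs by Montel's theorem. The points of the limit arc are forward asymptotic to one another.

Shorten the arc by a factor $K$, so that all its tangents are admissible. By Lemma 3(b), $\psi$ changes along it at speed at least $k/K$. So the arc contains a graph over $\psi\in[-\pi,\pi]$ through $y$.

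By Gronwall's inequality, this graph is within $C\epsilon_N$ of the solution curve through $y$. If $N=\infty$ the two coincide, and (a) follows.

If $N<\infty$, then $Tx'$ is within $k^2\epsilon_N$ of a point of $G_N(5\eta)$. By (3), the norms of $DT^n$ at two points at distance $d$ differ by at most $CM^{2n}d$. For $n\le N$ and $N\ge5$, this difference is at most $CM^{n/2}$ in our case. Hence $Tx'\in G_N(6\eta)$.

**Step 4: proof of (b).** On each cap $\{\pm Y\ge k^{-\alpha}\}$ the pair $(z_0,z_1)$ is a coordinate system with convex, elliptical range. In it $\mu$ has density $1/(4\pi|Y\sin p|)$. The azimuths of $Rx$ and of $RJx=Ix$ are $K$-Lipschitz functions of $(z_0,z_1)$.

So the map $(z_0,z_1)\mapsto(\zeta\circ J,\zeta)$ differs from the identity by a map of size $O(1/k)$ with Lipschitz constant $K/k$. It is injective, and its Jacobian is $1+O(K/k)$ almost everywhere. The displacement changes the density by a factor $1+O(K/k)$. The two caps miss area $k^{-\alpha}$, and (b) follows. ∎

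**Corollary 7.** *For $N\ge5$, the set $\mathcal X_N=\{x:\ Tx\notin G_N(6\eta),\ TJx\notin G_N(6\eta)\}$ satisfies*

$$\mu(\mathcal X_N)\le C\big(q_N(\eta)^{5/4}+k^{-\alpha}\big).$$

*Proof.* Let $E$ be the set of values not taken by $\zeta$ on $T^{-1}(G_N(\eta)\setminus\mathcal D)$, and put $E'=E\cap[-1,1]$. By (b), $|E'|\le2q_N(\eta)+Ck^{-\alpha}$. By (a), both $\zeta(x)$ and $\zeta(Jx)$ lie in $E$ when $x\in\mathcal X_N$.

Given $z_0$, we have $z_1=z_0\cos p-\rho\sin p\cos\phi$ with $\phi$ uniform. So the conditional probability of $z_1\in E'$ is at most $C(|E'|/\rho)^{1/2}$. Therefore

$$\mathbb P(E\times E)\le C|E'|^{1/2}\int_{E'}(1-z^2)^{-1/4}dz\le C|E'|^{5/4}.$$

Apply (b) once more. ∎

## 6 The chaotic sea

### 6.1 Growth at all times

For $s\le t$ define the deficit

$$\Delta(s,t)=t-s-\log_M\|DT^{t-s}(x_s)\| .$$

Extending the interval by one step at either end increases $\Delta$ by an amount in $[0,2]$.

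We use the maximal ergodic inequality in the following form. The points for which some initial segment of the orbit spends a fraction at least $\delta$ of its time in a set $E$ have area at most $\mu(E)/\delta$.

**Lemma 8.** *For $1\le N<\infty$, $\;q_N(\eta)\le C\big(q_{N-1}(1/10)+k^{-\alpha}\big)$.*

*Proof.* Let $E=\mathcal D\cup(\mathbb S\setminus JG_{N-1}(1/10))$, and suppose that $x_j\notin E$ with $1\le j<N$.

The most expanded vector of $DT^j(x)$ is mapped to a multiple of the most contracted unit vector $v$ of $DT^{-j}(x_j)$. Lemma 2 at $Jx_j$ gives $|DT^{-1}v|\le M^{-3/5}$. By Lemma 3(a),

$$\Delta(0,j+1)-\Delta(0,j)\le3\alpha .$$

For $j=0$ the same holds, using $v=a\times x/\rho$. Hence for $n\le N$,

$$\Delta(0,n)\le3\alpha n+2\,\#\{j<n:x_j\in E\}.$$

If $\Delta(0,n)>\eta n$, the count is at least $\eta n/4$. The maximal inequality finishes the proof. ∎

**Lemma 9.** *For $0\le N<\infty$, $\;q_N(1/10)\le C\big(q_N(\eta)^{5/4}+k^{-\alpha}\big)$.*

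*Proof.* Fix a large constant $n_1$. We have $q_0=0$ and $q_N(1/10)\le q_N(\eta)$. Iterating Lemma 8 therefore gives $q_N(1/10)\le Ck^{-\alpha}$ for $N\le n_1$.

It remains to treat the points with $\Delta(0,n)>n/10$ for some $n_1<n\le N$. Put $\varepsilon=6\eta=\kappa/200$. In $[0,n]$, let $u$ be the largest time with $\Delta(0,u)\le\varepsilon n$. Let $v$ be the smallest time with $\Delta(v,n)\le\varepsilon n$.

*Case $v-u\ge\varepsilon n$.* For $u+2\le t\le v-2$, both $\Delta(0,t-1)$ and $\Delta(t+1,n)$ exceed $\varepsilon n$. Since $TJx_t=Jx_{t-1}$, this gives $x_t\in\mathcal X_N$. There are at least $\varepsilon n/2$ such times. The points in this case thus have area at most $C\mu(\mathcal X_N)$, and Corollary 7 applies.

*Case $v-u<\varepsilon n$.* Now $\Delta(0,u)\le\varepsilon n$ and $\Delta(u,n)\le3\varepsilon n$. As $\Delta(0,n)>n/10$, both $u$ and $n-u$ are at least $l=\lfloor n/40\rfloor$.

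Let $f_\pm$ be the most contracted unit vectors of $\mathsf A_+=DT^{n-u}(x_u)$ and $\mathsf A_-=DT^{-u}(x_u)$. Then

$$\|DT^n(x)\|\ge\frac{|\mathsf A_+f_-|}{|\mathsf A_-f_-|}\ge\|\mathsf A_+\|\,\|\mathsf A_-\|\sin\angle(f_+,f_-).$$

Hence $\sin\angle(f_+,f_-)\le M^{-n/10+4\varepsilon n}\le M^{-2l}$.

Iterating back from the two ends of $[0,n]$ gives $|DT^{\pm l}f_\pm|\le M^{-l+3\varepsilon n}$. Consequently

$$|DT^{\pm l}f_-|\le2M^{-l+3\varepsilon n}\le M^{-(1-\kappa)l}.$$

So either more than $\kappa l$ of the points $x_0,\dots,x_n$ lie in $\mathcal D$, or $x_u\in Z_l$. The first alternative has total area at most $Ck^{-\alpha}$, by the maximal inequality. By Proposition 5, the second has total area at most

$$\sum_{n>n_1}(n+1)k^{-c\lfloor n/40\rfloor}\le1/k .\qquad∎$$

Together, Lemmas 8 and 9 give

$$q_N(\eta)\le C_1\big(q_{N-1}(\eta)^{5/4}+k^{-\alpha}\big),\qquad q_0(\eta)=0,$$

with $C_1$ independent of $N$ and $k$. For large $k$, induction yields $q_N(\eta)\le2C_1k^{-\alpha}$ for all $N$. Hence

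$$\mu(G_\infty(\eta))\ge1-Ck^{-\alpha}. \tag{12}$$

### 6.2 Proof of the Theorem

We use two results of Pesin [11] for smooth area-preserving diffeomorphisms of a compact surface.

- The metric entropy equals the integral of the top Lyapunov exponent.
- An ergodic component of positive area with nonzero exponents consists of finitely many cyclically permuted pieces. The corresponding power of the map is Bernoulli on each piece.

**The Bernoulli component.** Let $E$ be invariant under $T^l$ for some $l\ge1$. We begin with Hopf's argument. Approximate $1_E$ in $L^1$ by continuous functions and take their upper forward Birkhoff averages under $T^l$. A subsequence of these averages converges to $1_E$ almost everywhere. Each of them takes equal values at forward asymptotic points. So, up to a null set, $E$ is a union of classes of forward asymptotic points. The same holds for the $T^l$-invariant set $JE$.

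By Proposition 6(a) with $N=\infty$ and (12), there are indicator functions $f_0,f_1$ on $\mathbb R$ such that

$$f_0(\zeta(Jx))=1_E(x)=f_1(\zeta(x))$$

outside a set of area $Ck^{-\alpha}$. By Proposition 6(b),

$$\mathbb P\{f_0(z_0)\neq f_1(z_1)\}\le Ck^{-\alpha}.$$

By the addition theorem, the operator $f\mapsto\mathbb E[f(z_1)\mid z_0]$ has the Legendre polynomials $P_j$ as eigenfunctions, with eigenvalues $P_j(\cos p)$. Since $\sin p\ne0$, we have $\chi=\sup_{j\ge1}|P_j(\cos p)|<1$. Therefore

$$Ck^{-\alpha}\ge\operatorname{Var}f_0+\operatorname{Var}f_1-2\chi\sqrt{\operatorname{Var}f_0\operatorname{Var}f_1}\ge(1-\chi)\operatorname{Var}f_1 .$$

So every $T^l$-invariant set has area at most $Ck^{-\alpha}$ or at least $1-Ck^{-\alpha}$, with $C$ independent of $l$.

When $Ck^{-\alpha}<1/3$, the small invariant sets are closed under countable unions. The complement of one of maximal area is an ergodic component $\Lambda_l$ of $T^l$, with area at least $1-Ck^{-\alpha}$.

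The set $T\Lambda_l$ is also an ergodic component of $T^l$ with area above $1/2$, so it equals $\Lambda_l$. Hence all the sets $\Lambda_l$ equal one set $\Lambda$, up to null sets, and every power of $T$ is ergodic on $\Lambda$. By (12), the exponent on $\Lambda$ is positive. Pesin's decomposition thus has a single piece, which proves part 1.

**The entropy.** Let $E^u$ be the unstable Oseledets direction on $\Lambda$, and let $\lambda$ be the exponent there. Then

$$\lambda\,\mu(\Lambda)=\int_\Lambda\log\|DT|_{E^u}\|\,d\mu .$$

At almost every point of $\Lambda\cap JG_\infty(\eta)\setminus\mathcal D$, the backward contracted vector given by Lemma 2 spans $E^u$. By Lemma 3(a), the integrand there equals

$$\log(k|\sin p|)+\log|Y|+\log\rho(Tx)-\log\rho(x)+O(k^{-1/2}).$$

The rest of the sphere has area $O(k^{-\alpha})$, and the integrand is always bounded in modulus by $\log M$. The integrals of $|\log|Y||$, $|\log\rho|$ and $|\log\rho\circ T|$ over a set of that area are $O(k^{-\alpha}\log k)$.

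Over the whole sphere, the two terms with $\rho$ cancel by invariance. Since $Y$ is uniform on $[-1,1]$, we have $\int\log|Y|\,d\mu=-1$. Thus

$$\lambda=\log(k|\sin p|)-1+O(k^{-\alpha}\log k).$$

Outside $\Lambda$ the exponent lies in $[0,\log M]$. Pesin's formula gives the same expansion for $h_\mu(T)$, which proves part 2.

**Statistical complexity.** Part 3 follows from part 1 and Lemma 1. ∎

## 7 Conclusion

For every precession angle with $\sin p\neq0$ and every large kick strength, the kicked top has one Bernoulli component that fills the sphere up to area $O(k^{-\alpha})$. Its entropy is $\log(k|\sin p|)-1+o(1)$. The behaviour $H\to1$, $\mathcal C\to0$ observed in [4] therefore holds as $k\to\infty$ for all four complexity measures, with a power rate and at every resolution.

The argument allows regular islands in the complement of $\Lambda$, so it does not assert that the complexity vanishes exactly at any finite $k$. The constants $\alpha$ and $k_0$ are not optimized, and the moderate kick strengths simulated in [4] remain outside the theorem.
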